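\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Energy scaling laws for crystals on curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to universal constants, the excess ground state energy of $N$ particles on a partially covered sphere or on a hyperbolic plane of curvature $\pm R^{-2}$, interacting through a pair potential with a well of width $\delta$.
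It is of order $\sqrt N+N/w$, where $w=\max\{1,\delta^{2/5}R^{4/5},\delta R\}$ is the mean width of the crystal.
No reference lattice is assumed, and voids, cracks, dislocations and disclinations are all admissible.
This proves the $R^{4/5}$ law predicted in the physics literature when $R\lesssim\delta^{-3}$.
For $R\gg\delta^{-3}$ that law remains correct among defect-free configurations, but fails for ground states, which must contain topological defects.
The main tool is a geometric rigidity estimate for perforated crystals that requires no separation of the holes.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

A piece of the triangular lattice cannot be laid on a curved surface without strain, and the strain grows with the size of the piece.
A crystal on such a surface has two ways of limiting its elastic energy.
It can create \textbf{free boundary}, splitting into narrow ribbons or small islands, or it can admit \textbf{topological defects}, which screen the curvature.
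The first response was observed in colloidal crystals with short-range attraction on spherical droplets \cite{MPNM14}; the second underlies the theory of grain boundary scars \cite{BNT00}.
Curved crystals are a standard example of self-limiting, geometrically frustrated assembly \cite{Gra16,HG21}.

The existing theory compares explicit families of shapes within linearized elasticity.
For defect-free caps, rings and ribbons on a sphere of radius $R$, it predicts a preferred width of order
\begin{equation}\label{eq:SG}
(\text{line tension}/\text{Young modulus})^{1/5}R^{4/5},
\end{equation}
see \cite{SG05} and \cite[Sec.~II.B]{Gra16}; particle simulations give the exponent $0.83\pm0.06$ \cite{PBS17}.
Domains with scars were studied in \cite{CT05}, where the stretching energy was found to grow linearly with the size of the domain.
How relaxation by defects competes with other modes, such as reshaping of the boundary, is listed as an open question in \cite{AG16}.
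On the rigorous side, crystallization for short-range potentials is well understood in the plane \cite{HR80,Rad81,The06,DF18,BL15}, as is the energy of planar low-angle grain boundaries \cite{LL16}.
We know of no ansatz-free bound that captures \eqref{eq:SG}, with or without defects.
In this paper we resolve the competition at the level of scaling laws, for a particle model.

\subsection{The model}

\paragraph{Particles.}
Let $M$ be the sphere or the hyperbolic plane of curvature $K=\pm R^{-2}$, with geodesic distance $d$.
A configuration is a set $X\subset M$ of $N$ points.
The points interact through the potential
\[
V_\delta(r)=\begin{cases}
+\infty & r<1-\delta,\\
-1+\delta^{-2}(r-1)^2 & |r-1|\le\delta,\\
0 & r>1+\delta.
\end{cases}
\]
Thus the lattice spacing and the line tension are of order one, and the Young modulus is of order $\delta^{-2}$.
We consider only configurations of finite energy, and assume throughout that $\delta\le\delta_0$ and $R\ge R_0$ for suitable absolute constants.
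On the sphere we assume partial coverage, $N\le R^2$.

A \textbf{bond} is a pair of particles at distance at most $1+\delta$.
A particle has at most six bonds, so the bulk energy of a flat crystal is $-3$ per particle.
The \textbf{excess energy} is
\[
\E(X)=3N+\sum_{\{x,y\}\subset X}V_\delta(d(x,y))=\frac12\sum_{x\in X}(6-\deg x)+\frac{S}{\delta^2},
\qquad S=\sum_{\text{bonds}}(d(x,y)-1)^2 .
\]
Let $P$ be the number of \textbf{boundary particles}, that is, those with fewer than six bonds. Then
\begin{equation}\label{eq:PS}
\tfrac12P+\delta^{-2}S\le \E(X)\le 3P+\delta^{-2}S .
\end{equation}
The precise shape of the well is immaterial: any potential for which $V_\delta+1$ is comparable to $\delta^{-2}(r-1)^2$ in the well has a comparable excess energy.

\paragraph{Defect-free configurations.}
Identify $\R^2$ with $\mathbb C$, let $e_1,e_2,e_3$ be the cube roots of unity, and let $\Lambda$ be the triangular lattice they generate.
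We call $X$ \textbf{defect-free} if there is a map $X\to\Lambda$ that sends bonds to pairs at distance one and is injective on the neighbors of each particle.
This excludes dislocations and disclinations, but allows any number of components, vacancies, voids and cracks.

\subsection{Main results}

Set
\[
w_0=\max\{1,\ \delta^{2/5}R^{4/5}\},\qquad w=\max\{w_0,\ \delta R\}.
\]

\begin{theorem}[Energy scaling law for curved crystals]\label{thm:main}
There is an absolute constant $C$ such that
\[
\frac1C\Big(\sqrt N+\frac Nw\Big)\le\inf_{|X|=N}\E(X)\le C\Big(\sqrt N+\frac Nw\Big).
\]
\end{theorem}

\begin{theorem}[Energy scaling law without defects]\label{thm:free}
If the infimum is restricted to defect-free configurations, the same bounds hold with $w_0$ in place of $w$.
\end{theorem}

The term $\sqrt N$ is the usual surface energy, and it dominates when $N\lesssim w^2$.
For larger $N$ there are three regimes:
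\begin{itemize}
\item If $R\lesssim\delta^{-1/2}$, then $w\simeq1$. A fixed fraction of the cohesive energy is lost, however the particles are arranged.
\item If $\delta^{-1/2}\lesssim R\lesssim\delta^{-3}$, then $w\simeq\delta^{2/5}R^{4/5}$, which is \eqref{eq:SG}. Strained single crystals are optimal, and defects cannot improve the scaling.
\item If $R\gtrsim\delta^{-3}$, then $w\simeq\delta R$. The bound is attained by domains containing a hierarchy of low-angle grain boundaries, made of dislocations with hollow cores.
\end{itemize}
At the last transition $w\simeq R^{2/3}$.
Up to a logarithm, this is the size at which dislocations are expected to enter a spherical cap \cite[Sec.~II.B.3]{Gra16}.
Note that the third regime carries no logarithmic factor.

The lower bound in Theorem~\ref{thm:main} comes from an inequality whose constant is independent of the potential.

\begin{theorem}\label{thm:ineq}
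For every configuration and every $\ell\ge1$,
\begin{equation}\label{eq:ineq}
N\le C\Big(\ell P+\max\Big\{\frac{R^4}{\ell^4},\frac{R^2}{\ell}\Big\}S\Big).
\end{equation}
\end{theorem}

It also shows that $w$ is the mean width $N/P$ of every low-energy crystal.

\begin{corollary}\label{cor:width}
Let $T\ge1$ and $\E(X)\le TN/w$. Then $N/(CTw)\le P\le 2TN/w$.
If moreover $\delta^3R\ge CT^5$, then $X$ is not defect-free.
\end{corollary}

By Theorem~\ref{thm:main}, this applies to ground states with $N\ge w^2$, with an absolute constant $T$.
These results do not determine the shape of the domains.
Islands, ribbons and branched domains of width $w$ are expected to differ only in the prefactor, which we do not identify.

\paragraph{Proof strategy.}
Away from its boundary particles, a configuration has local charts to the plane, which are unique up to lattice symmetries.
The Friesecke--James--M\"uller (FJM) rigidity estimate applies in each chart.
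We first show that a disc of radius $\ell$ with $n\ll\ell$ holes has elastic energy $E$ satisfying $(n+1)E\gtrsim K^2\ell^6$.
The holes may cluster arbitrarily and carry any Burgers vectors.
Unlike the rigidity estimate for incompatible fields of \cite{MSZ14}, this bound requires no extension of the strain into the holes.

Next we use the quantization of Burgers vectors.
Reducing the displacement modulo the lattice, we show that on scales below $R^{2/3}$ a region of small energy is close to a single perfect lattice, in spite of its holes.
This gives the $R^{4/5}$ law.
It also allows us to erase all low-energy holes at once, and the first estimate, applied to the resulting coarse crystal, gives the linear law.
The upper bounds are explicit constructions.

\paragraph{Notations.}
We write $a\lesssim b$ or $a=O(b)$ for $|a|\le Cb$ with an absolute constant $C$, and $a\simeq b$ for two-sided bounds.
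Geodesic balls are denoted by $B(o,r)$.
In conformal coordinates centered at $o\in M$ the metric is
\[
\phi^2|dx|^2,\qquad \phi(x)=\big(1+K|x|^2/4\big)^{-1}.
\]
We write $D(x,r)$ for Euclidean discs in these coordinates, and $D_r=D_r(o)=D(0,r)$.
All coordinate discs have radius much smaller than $R$, so $\phi$ is close to $1$.
The connection form
\[
\omega=-\partial_2\log\phi\,dx_1+\partial_1\log\phi\,dx_2
\]
satisfies $|\omega|\lesssim|K||x|$, $|\nabla\omega|\lesssim|K|$ and $d\omega=-K\phi^2\,dx$.
Let $f_y$ be the complex affine function whose real part is the first-order Taylor polynomial of $\log\phi$ at $y$, normalized by $\operatorname{Im}f_y(y)=0$. Then
\begin{equation}\label{eq:fy}
|e^{f_y(x)}|=\phi(x)\big(1+O(|K||x-y|^2)\big),\qquad d\operatorname{Im}f_y=\omega(y).
\end{equation}
In a circle or a torus, $|\cdot|$ denotes the distance to $0$.

\paragraph{Structure of the paper.}
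Section~\ref{sec:lower} contains the rigidity estimates and all the lower bounds, and Section~\ref{sec:upper} the constructions.
Appendix~\ref{sec:app} collects the elementary facts that connect particle configurations with the continuum objects of Section~\ref{sec:lower}.

\section{Lower bounds}\label{sec:lower}

We fix a small absolute constant $\eta>0$, then a large one $\ell_0\ge\eta^{-2}$, and finally $\delta_0$ and $R_0$.
Whenever a quantity is made small by the choice of $\eta$, the constant multiplying it is independent of $\eta$.

\subsection{Perforated crystals}

Let $\Lambda^*=\{b\in\R^2: 2b\cdot e_k\in\Z,\ k=1,2,3\}$.
This lattice contains $\Lambda$ and is invariant under rotation by $\pi/3$.
Let $G$ be the discrete group of rigid motions generated by this rotation and the translations in $\Lambda^*$.

A \textbf{crystal with core radius $a$} consists of a bounded open set $\Omega\subset M$, a finite set $Z\subset M$ with
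$\partial\Omega\subset\bigcup_{z\in Z}\overline B(z,a)$,
and a family of locally Lipschitz maps to $\R^2$, called charts, whose open domains cover $\Omega$.
We require that any two charts differ locally by an element of $G$, and that
\[
\sigma:=\dist(du,\SO(2))\le\tfrac12\quad\text{a.e.}
\]
If $u$ is a chart and $g\in G$, we regard $g\circ u$ as a chart too.
By continuation, every simply connected open subset of $\Omega$ carries a single chart.
The elastic energy in a set $U$ is $E(U)=\int_{U\cap\Omega}\sigma^2$.
In coordinates,
\[
\nabla u=\phi\,\big(e^{i\theta}+O(\sigma)\big),
\]
where $e^{i\theta}$ is the rotation nearest to $\phi^{-1}\nabla u$.
The angle $\theta$ is independent of the chart as an element of $\T=\R/\frac\pi3\Z$; we call it the \textbf{orientation}.

The following statement is proved in Appendix~\ref{sec:app}.

\begin{proposition}\label{prop:particles}
Every configuration satisfies $P\gtrsim\sqrt N+N/R$, and determines a crystal with core radius $2$ such that
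\begin{equation}\label{eq:disc}
|Z|\le7P,\qquad N\lesssim|\Omega|+P,\qquad E(\Omega)\lesssim S+K^2N,\qquad \sigma\lesssim\delta+|K|.
\end{equation}
If $x\in\Omega$ and $d(x,Z)>2$, then $D(x,1/5)$ carries a chart whose angle oscillates by less than $\pi/24$.
If $X$ is defect-free, there is a locally bi-Lipschitz map $u:\Omega\to\R^2$ that agrees locally with a chart up to an isometry of $\R^2$.
\end{proposition}

Consider a crystal with core radius $a$, a point $o$, and a length $a\le\ell\le\eta R$. We set
\[
n=|Z\cap D_{20\ell}|,\qquad E=E(D_{20\ell}),
\]
and say that the disc $D_\ell$ is \textbf{sparse} if $na\le\eta\ell$.
A \textbf{chord} is the intersection of $D_{10\ell}$ with a straight line at distance less than $\ell$ from the origin.
It is \textbf{free} if its distance from $Z\cap D_{20\ell}$ is at least $100a$.
The chords $I_t$ of a given direction are parametrized by their offset $t\in(-\ell,\ell)$, and the proportion of non-free ones is $O(na/\ell)$. We write
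\[
\av F=\frac1\ell\int_{\{t:\,I_t\text{ free}\}}F(I_t)\,dt .
\]
Null sets of chords are disregarded.

Free chords do not meet $\partial\Omega$, and two chords making an angle of at least $\pi/4$ intersect.
Hence in a sparse disc either all free chords lie in $\Omega$, or none of them meets $\Omega$.
We call the disc \textbf{full} or \textbf{empty}, respectively. We have
\begin{equation}\label{eq:dich}
|D_\ell\setminus\Omega|\lesssim na\ell\quad\text{if it is full},\qquad
|D_\ell\cap\Omega|\lesssim na\ell\quad\text{if it is empty}.
\end{equation}
The second bound also holds trivially if the disc is not sparse.
Cover $M$ by discs $D_\ell(o_j)$ such that the discs $D_{20\ell}(o_j)$ have bounded overlap.
Summing over $j$ shows that
\begin{equation}\label{eq:cover}
\text{if }\ \ell^2\lesssim\alpha n+\beta E\ \text{ in every full disc, then }\ |\Omega|\lesssim(a\ell+\alpha)|Z|+\beta E(\Omega).
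\end{equation}

\subsection{The orientation along chords}

We use the FJM theorem in the following form \cite[Theorem~3.1]{FJM02}, \cite[Theorem~5]{FJM06}.
If $U\subset\R^2$ is a bounded Lipschitz domain and $u\in W^{1,2}(U;\R^2)$, there is $Q\in\SO(2)$ with
\[
\int_U|\nabla u-Q|^2\le C_U\int_U\dist^2(\nabla u,\SO(2)).
\]
The constant is invariant under dilations, and uniform over uniformly bi-Lipschitz equivalent domains.
To treat annuli we cover them by half-annuli, as in \cite[Theorem~4.4]{KM26} and \cite[Proposition~2.3]{KMP26}; see also \cite{SZ12}.

\begin{lemma}\label{lem:annulus}
Let $U\subset\Omega\cap D_{20\ell}$ be a disc of radius $r$, or an annulus with outer radius $r$ and inner radius at most $r/2$, centered at $y$.
There is an affine function $\theta_U$ with $d\theta_U=\omega(y)$ such that
\[
\int_U|\theta-\theta_U|^2\lesssim E(U)+K^2r^6,
\]
where the difference is measured in $\T$.
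\end{lemma}

\begin{proof}
Let $\psi$ be holomorphic with $\psi'=e^{f_y}$.
Since $|\psi'-1|\le1/2$ on $D_{20\ell}$, the map $\psi$ is uniformly bi-Lipschitz.
If $U$ is a disc, it carries a chart $u$, and by \eqref{eq:fy}
\[
\dist\big(\nabla u\,(\nabla\psi)^{-1},\SO(2)\big)\lesssim\sigma+|K|r^2 .
\]
Applying the FJM theorem to $u\circ\psi^{-1}$ gives the claim, with $\theta_U=c+\operatorname{Im}f_y$ for some constant $c$.

If $U$ is an annulus, cover it by four half-annuli, each rotated by $\pi/2$ from the previous one.
After rescaling they are uniformly bi-Lipschitz equivalent to a half-disc, so the argument applies to each.
Consecutive half-annuli overlap in area $\simeq r^2$.
The four constants $c$ therefore agree in $\T$ up to $O\big((E(U)+K^2r^6)^{1/2}/r\big)$, and any one of them can be used on all of $U$.
\end{proof}

For a chord $I\subset\Omega$, let $\int\omega$ denote the primitive of $\omega$ along $I$ vanishing at its midpoint, and set
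\[
\osc(I)=\min_{c\in\T}\Big(\frac1{|I|}\int_I\Big|\theta-\int\omega-c\Big|^2\Big)^{1/2}.
\]
We denote by $c_I$ a minimizing constant, chosen measurably.

\begin{proposition}\label{prop:osc}
Let $D_\ell$ be full, and let $0<h\le\ell/\sqrt{n+1}$. Then, for every direction,
\[
\av\osc\lesssim\frac{\sqrt E}{h}+|K|\ell h .
\]
\end{proposition}

\begin{proof}
In this proof $Z$ stands for $Z\cap D_{20\ell}$, and $\rho(x)$ is the Euclidean distance from $x$ to $Z$.
A plain Whitney decomposition would lose a logarithm.
We avoid this by merging all the squares that surround an isolated cluster, as in a compressed quadtree \cite{HP11}.

\textbf{Step 1: Whitney squares.}
Among the dyadic squares $W$ with center $x_W$ and side $r_W\in\{h,h/2,\dots\}$, take the maximal ones satisfying $\rho(x_W)\ge4r_W$.
Keep only those that meet a free chord.
If $r_W<h$, then $\rho(x_W)<9r_W$ by maximality.
It follows that the sides of touching squares differ by a factor of at most $2$, and that the discs $U_W=D(x_W,2r_W)$ have bounded overlap.
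Since $W$ contains a point where $\rho\ge100a$, we have $\rho\ge\max\{2r_W,40a\}$ on $U_W$.
In particular $U_W\subset\Omega$.

Call $W$ \emph{quiet} if $r_W\le h/1000$ and the nonempty set
\[
Y_W=Z\cap D(x_W,1000r_W)
\]
has diameter at most $r_W/10$.
In that case $Y_W\subset D(x_W,10r_W)$, so two touching quiet squares have the same cluster $Y_W$.

\textbf{Step 2: Counting the other squares.}
We claim that only $O(\ell^2/h^2)$ squares are not quiet.
This is clear for those with $r_W>h/1000$.
For the rest, enumerate $Z$ greedily: $z_1$ is arbitrary, $t_1=\infty$, and $z_j$ maximizes $t_j=\dist(z_j,\{z_1,\dots,z_{j-1}\})$.
The sequence $t_j$ is nonincreasing, and for every $t>0$ each point of $Z$ lies within distance $t$ of some $z_j$ with $t_j>t$.

Suppose $\diam Y_W>r_W/10$ and take $t=r_W/40$.
We obtain $i<j$ with $z_i,z_j\in D(x_W,1001r_W)$ and $t_j>r_W/40$.
Also $t_j\le|z_i-z_j|\le2002r_W$.
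Thus $r_W\simeq t_j$ and $|x_W-z_j|\lesssim t_j$, and each index $j$ can arise from only $O(1)$ squares.
As $n\le\ell^2/h^2$, the claim follows.

\textbf{Step 3: Annuli.}
For each cluster $Y$ of a quiet square, choose $z_Y\in Y$ and set
\[
A_Y=\Big\{x:\ 10\max\{\diam Y,a\}<|x-z_Y|<\min\big\{h,\tfrac1{10}\dist(z_Y,Z\setminus Y)\big\}\Big\}.
\]
Let $W$ be quiet with $Y_W=Y$.
On $U_W$ we have $20\max\{\diam Y,a\}\le|x-z_Y|\le12r_W$, while the outer radius of $A_Y$ is at least $99r_W$.
Hence $U_W\subset A_Y$, and the ratio of the radii is at least $2$.
For $x\in A_Y$ we have $\rho(x)\ge9a$ and $Y=Z\cap D(x,2\rho(x))$.
Therefore $A_Y\subset\Omega$, and the annuli of distinct clusters are disjoint.

Apply Lemma~\ref{lem:annulus} to $A_{Y_W}$ if $W$ is quiet, and to $U_W$ otherwise.
Call the resulting affine function $\theta_W$; it depends only on $Y_W$ in the first case.
All these domains have radius at most $2h$, and they have bounded overlap. Thus
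\[
b_W^2:=\int_{U_W}|\theta-\theta_W|^2\quad\text{satisfy}\quad\sum_Wb_W^2\lesssim b^2:=E+K^2h^4\ell^2,
\]
and $|d\theta_W-\omega|\lesssim|K|h$ on $U_W$.

\textbf{Step 4: Summing along chords.}
Let $\tilde\theta=\theta_W$ on $W$.
There is no jump between two quiet squares.
If $W$ and $W'$ touch at $p$, then $U_W\cap U_{W'}$ contains a disc about $p$ of radius $\simeq r_W$.
Comparing both affine functions with $\theta$ on this disc gives
\[
|\theta_W(p)-\theta_{W'}(p)|\lesssim\frac{b_W+b_{W'}}{r_W}+|K|hr_W .
\]
The chords passing from $W$ to $W'$ have offsets in a set of measure $O(r_W)$.
By Step 2, only $O(\ell^2/h^2)$ pairs produce a jump.
If $J(I)$ is the sum of the jumps along $I$, the Cauchy--Schwarz inequality yields
\[
\av J\lesssim\frac1\ell\Big(\frac\ell h\,b+|K|h\ell^2\Big)\lesssim\frac{\sqrt E}h+|K|\ell h .
\]
The total variation of $\tilde\theta-\int\omega$ along $I$ is at most $J(I)+C|K|h\ell$.
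Finally, $\av{(|I|^{-1}\int_I|\theta-\tilde\theta|^2)^{1/2}}\lesssim b/\ell\le b/h$.
Adding these contributions proves the proposition.
\end{proof}

\begin{corollary}\label{cor:nE}
In every full disc, $(n+1)E\gtrsim K^2\ell^6$.
\end{corollary}

\begin{proof}
Choose a rectangle $[s_1,s_2]\times[t_1,t_2]$ at random, with $s_1,t_1$ uniform in $(-\ell,-\ell/2)$ and $s_2,t_2$ uniform in $(\ell/2,\ell)$.
With probability at least $1/2$, its four sides lie on free chords.
The increments of $\theta$ along the four sides sum to zero in $\T$.
So, modulo $\pi/3$, the circulation of $\omega$ around the rectangle is bounded by the sum of the eight values of $|\theta-\int\omega-c_I|$ at the endpoints of the sides.
By Stokes' theorem the circulation has size $\simeq|K|\ell^2$, which is less than $\pi/6$.
Taking expectations,
\[
|K|\ell^2\lesssim\frac{\sqrt E}h+|K|\ell h .
\]
Choose $h=\tau\ell/\sqrt{n+1}$, with an absolute $\tau$ small enough to absorb the last term.
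\end{proof}

\subsection{Rigidity below the scale $R^{2/3}$}

We now use the translational periodicity. For a rigid motion $A$ of the plane and $x\in\Omega$, set
\[
\Gamma_A(x)=\min\Big\{1,\ \min_u\big(|u(x)-A(x)|+|\nabla u(x)-\nabla A|\big)\Big\},
\]
where $u$ ranges over the charts at $x$. Outside $\Omega$, set $\Gamma_A=1$.
Let $\|\cdot\|_r$ denote the root mean square over $D_r$.

\begin{proposition}\label{prop:small}
Consider the crystal of Proposition~\ref{prop:particles}.
Let $\ell_0\le\ell\le\eta R^{2/3}$ and let $D_\ell$ be full. Then:
\begin{itemize}
\item[(a)] $E\gtrsim K^2\ell^6$.
\item[(b)] If $E\le\eta$, there is a rigid motion $A$ with $\|\Gamma_A\|_{\ell/100}^2\lesssim E+n/\ell$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $K^2\ell^6\le\eta^6$, we may assume $E\le\eta$ in both parts.

\textbf{Step 1: A common orientation.}
Set $\mu=\sqrt{(n+1)E/\ell}+|K|\ell^{5/2}$, so that $\mu^2\lesssim E+K^2\ell^5\lesssim\eta$.
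Since $|\int\omega|\lesssim|K|\ell^2$, Proposition~\ref{prop:osc} with $h=\ell/\sqrt{n+1}$ gives
\[
\av{\Big(\frac1{|I|}\int_I|\theta-c_I|^2\Big)^{1/2}}\lesssim\frac\mu{\sqrt\ell}.
\]
If free chords $I,I'$ cross at $x$, then $|c_I-c_{I'}|\le|\theta(x)-c_I|+|\theta(x)-c_{I'}|$.
By Fubini's theorem, for two directions at an angle of at least $\pi/4$, the mean of $|c_I-c_{I'}|$ over pairs of free chords is $O(\mu/\sqrt\ell)$.
Applied to the two coordinate directions, this gives $\bar\theta\in\T$ with $\av{|c_I-\bar\theta|}\lesssim\mu/\sqrt\ell$ for both.
Any other direction can be compared with one of these two, so the same bound holds for it.
Rotating the coordinates, we may assume $\bar\theta=0$. Then, for every direction,
\begin{equation}\label{eq:Theta}
\av\Theta\lesssim\mu,\qquad\text{where }\ \Theta(I)=\Big(\int_I|\theta|^2\Big)^{1/2}.
\end{equation}

\textbf{Step 2: The displacement modulo the lattice.}
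Suppose that some chart $u$ has angle in $(-\pi/6,\pi/6)$ near $x$.
Such charts differ by translations, so
\[
v(x)=u(x)-x\in\R^2/\Lambda^*
\]
is well defined. At all other points put $v=0$.
The functions $\chi_k=2v\cdot e_k$ take values in $\R/\Z$ and satisfy
\begin{equation}\label{eq:sum}
\chi_1+\chi_2+\chi_3=0 .
\end{equation}
Moreover, $|v|\simeq|\chi_1|+|\chi_2|$.

Call a free chord \emph{tame} if $\Theta\le1/10$.
Then $|\theta|<\pi/8$ near the chord: otherwise, by Proposition~\ref{prop:particles}, we would have $|\theta|\ge\pi/12$ on a subsegment of length $1/5$.
Hence $v$ is Lipschitz along a tame chord, and if its direction is $e$,
\begin{equation}\label{eq:dv}
|\partial_ev|\lesssim|\theta|+\sigma+|K|\ell^2,\qquad
e\cdot\partial_ev=-\tfrac14K|x|^2+O(\sigma+\theta^2+K^2\ell^4).
\end{equation}

\textbf{Step 3: Proof of (a).}
Let $r=\ell/2$ and $y\in D_{\ell/2}$, and consider the regular hexagon with vertices $y\pm re_k$.
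One diameter and two sides are parallel to each $e_k$; we orient them along $e_k$.
Add the increments of $\chi_k$ along the diameters and subtract those along the sides, always using the index $k$ of the segment's direction.
The vertex $y\pm re_j$ contributes $\pm(\chi_1+\chi_2+\chi_3)$, so the total vanishes in $\R/\Z$.

The diameters and the sides both have total length $6r$ and centroid $y$.
The integrals of $|x-y|^2$ over them are $2r^3$ and $5r^3$, respectively.
If the nine segments lie on tame chords $I$, then \eqref{eq:dv} therefore gives
\[
\dist\big(\tfrac32Kr^3,\Z\big)\lesssim\sum_I\Big(\int_I\sigma+\Theta(I)^2\Big)+K^2\ell^5 .
\]
For $y$ uniform in $D_{\ell/2}$, each of the nine offsets has density $O(1/\ell)$.
Also $\av{\int_I\sigma}\lesssim\sqrt E$.
By sparseness, \eqref{eq:Theta} and Markov's inequality, we can choose $y$ so that all nine chords are free, with $\Theta\lesssim\mu$ and $\int_I\sigma\lesssim\sqrt E$.
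They are then tame. Since $|K|r^3\le\eta^3$, we conclude that
\[
|K|\ell^3\lesssim\sqrt E+E+K^2\ell^5 .
\]
The last term can be absorbed, and $E\le\sqrt E$. This proves (a).

\textbf{Step 4: Difference estimates.}
If $n=0$, then $D_{10\ell}$ carries a single chart, and (b) follows from the FJM theorem, the Poincar\'e inequality and (a).
Assume $n\ge1$ and set $\e^2=E+n/\ell\le2\eta$.
By (a), $\mu\lesssim\sqrt{nE/\ell}\le\e^2$.
Hence, in each direction, the proportion of chords that are not tame is $O(\e^2)$, and $\av{\mathbf 1_{\rm tame}\Theta^2}\lesssim\e^2$.

Write $\Delta^k_hf(x)=f(x+he_k)-f(x)$. We claim that
\begin{equation}\label{eq:diff}
\|\Delta^k_h\chi_k\|_\ell\lesssim\e\quad(|h|\le\ell),\qquad
\|\Delta^3_hv\|_\ell\lesssim\e\quad(|h|\le\sqrt\ell).
\end{equation}
The functions are bounded, so chords that are not tame contribute $O(\e^2)$ to the squared norms.
On a tame chord, \eqref{eq:dv} gives
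\[
|\Delta_h^k\chi_k|\lesssim|K|\ell^3+\int_I\sigma+\Theta^2,\qquad
\int_{I\cap D_\ell}|\Delta^3_hv|^2\lesssim h^2\Big(\Theta^2+\int_I\sigma^2+K^2\ell^5\Big).
\]
Averaging over chords and using (a) proves \eqref{eq:diff}.

\textbf{Step 5: Proof of (b).}
We solve the approximate functional equation \eqref{eq:sum}, \eqref{eq:diff}, in the spirit of \cite{Hye41,BLR93}.
Every vector of length at most $2r$ is a combination of two of the $e_k$ with coefficients at most $2.4r$.
So if the differences of a function in two lattice directions, with steps up to $2.4r$, are $O(\e)$ in $\|\cdot\|_{5r}$, then it is within $O(\e)$ of a constant in $\|\cdot\|_r$.

Let $H=\ell/20$ and $|h|\le2H$.
By \eqref{eq:sum} and \eqref{eq:diff}, both
\[
\Delta^1_t\Delta^3_h\chi_1=\Delta^3_h\Delta^1_t\chi_1
\quad\text{and}\quad
\Delta^2_t\Delta^3_h\chi_1=-\Delta^3_h\Delta^2_t\chi_2-\Delta^2_t\Delta^3_h\chi_3
\]
are $O(\e)$ in $\|\cdot\|_{\ell/2}$ for $|t|\le\ell/4$.
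Hence there is $\alpha(h)\in\R/\Z$ such that
\[
\|\Delta^3_h\chi_1-\alpha(h)\|_{\ell/10}+\|\Delta^3_h\chi_2+\alpha(h)\|_{\ell/10}\lesssim\e .
\]
It follows that $\alpha(h+h')=\alpha(h)+\alpha(h')+O(\e)$ for $|h|,|h'|\le H$.
By \eqref{eq:diff}, $\alpha(h)=O(\e)$ for $|h|\le\sqrt\ell$.

On $[0,H]$, therefore, $\alpha$ has a real lift that starts at $O(\e)$ and changes by $O(\e)$ over steps of length at most $\sqrt\ell$.
The additivity defect of the lift is within $O(\e)$ of an integer.
This integer vanishes at $h'=0$ and cannot change under such steps, so the lift is additive up to $O(\e)$.
Let $\kappa=\alpha(H)/H$, which is $O(\e/\sqrt\ell)$, and let $m=\sup_{[0,H]}|\alpha(h)-\kappa h|$.
Compare $h$ with $2h$ if $h\le H/2$, and with $H-h$ otherwise.
This gives $m\le m/2+O(\e)$.
Thus $\alpha(h)=\kappa h+O(\e)$ for $|h|\le H$, negative $h$ being handled by additivity.

Set $\beta=\kappa/\sqrt3$ and $\tilde v(x)=v(x)-i\beta x$, with components $\tilde\chi_k=2\tilde v\cdot e_k$.
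Then $\Delta^k_h\tilde\chi_k=\Delta^k_h\chi_k$, and
\[
\Delta^3_h\tilde\chi_1=\Delta^3_h\chi_1-\kappa h,\qquad
\Delta^3_h\tilde\chi_2=\Delta^3_h\chi_2+\kappa h .
\]
Each of $\tilde\chi_1,\tilde\chi_2$ now has small differences in two directions.
Hence $\|\tilde v-b\|_{\ell/100}\lesssim\e$ for some $b\in\R^2$.
Let $A(x)=b+e^{i\beta}x$; it differs from $b+x+i\beta x$ by $O(\beta^2\ell)=O(\e^2)$ on $D_\ell$.
On tame chords, therefore,
\[
\Gamma_A\lesssim|\tilde v-b|+\e^2+|\theta|+\sigma+|K|\ell^2+|\beta| .
\]
Squaring and averaging over the chords of one direction proves (b).
\end{proof}

\subsection{Coarse-graining}

The next proposition erases the holes that carry little energy, at the price of enlarging the others.

\begin{proposition}\label{prop:coarse}
Let $(\Omega,Z)$ be the crystal of Proposition~\ref{prop:particles}, let $\ell_0\le L\le\eta R^{2/3}$, and set $F=E(\Omega)+|Z|/L$.
There is a crystal $(\Omega',Z')$ with core radius $L$, whose energy $E'$ satisfies
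\[
|Z'|+E'(\Omega')\lesssim F,\qquad|\Omega\setminus\Omega'|\lesssim L^2F .
\]
\end{proposition}

\begin{proof}
Let $r=L/1000$ and let $\{o_j\}$ be a maximal $r$-separated subset of $M$.
Denote by $n_j$ and $E_j$ the quantities $n$ and $E$ for $D_L(o_j)$, and set $\e_j^2=E_j+n_j/L$.
Then $\sum_j\e_j^2\lesssim F$.
Call $j$ \emph{bad} if $\e_j^2>\eta/2$.
There are $O(F)$ bad indices, and every other index is full or empty.
For full $j$ that are not bad, let $A_j$ be the rigid motion of Proposition~\ref{prop:small}(b), viewed as a map on $D_{L/100}(o_j)$.
By part (a), $|K|L^3\lesssim\e_j$.

\textbf{Step 1: Neighboring motions.}
Suppose that $j,k$ are not bad, $j$ is full, and $d(o_j,o_k)\le4r$.
Then $k$ is full by \eqref{eq:dich}.
We claim that there is $g_{jk}\in G$ such that, with $\e=\e_j+\e_k$,
\begin{equation}\label{eq:match}
|A_j-g_{jk}A_k|+L\,|dA_j-d(g_{jk}A_k)|\lesssim\e\quad\text{on }B(o_j,4r).
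\end{equation}
The change of coordinates from $o_j$ to $o_k$ is holomorphic, with derivative of modulus $1+O(|K|L^2)$ on $D_L$.
Up to errors allowed in \eqref{eq:match}, we may thus regard $A_k$ as a rigid motion in the coordinates of $o_j$.

Both $\Gamma_{A_j}$ and $\Gamma_{A_k}$ have root mean square $O(\e)$ on $B(o_j,r)$, and the charts at a point differ by elements of $G$.
After composing $A_k$ with a rotation in $G$, the complex affine map $A_j-A_k$ therefore has derivative of modulus $t\lesssim\e$, and $\dist(A_j-A_k,\Lambda^*)$ has root mean square $O(\e)$ on this ball.
The image of the ball is a disc of radius $\simeq tL$.
On such a disc the root mean square distance to $\Lambda^*$ is $\gtrsim\min\{1,tL\}$.
Hence $tL\lesssim\e$, and $A_j-A_k$ stays within $O(\e)$ of a single point of $\Lambda^*$.
This proves \eqref{eq:match}.
Since $G$ is discrete and $\e$ is small, $g_{jk}g_{kl}=g_{jl}$ whenever the three balls of radius $2r$ have a common point.

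\textbf{Step 2: Gluing.}
Set $Z'=\{o_j: j\text{ bad}\}$ and
\[
\Omega'=\bigcup_{j\text{ full, not bad}}B(o_j,2r)\ \setminus\ \bigcup_{j\text{ bad}}\overline B(o_j,2r).
\]
A point of $\partial\Omega'$ outside the bad balls would lie within distance $r$ of some $o_k$ that is not bad.
By Step 1 this $k$ is full, so the point would belong to $\Omega'$, which is impossible.
Thus $\partial\Omega'$ is covered by the bad balls.

Let $\{\zeta_k\}$ be a partition of unity subordinate to the balls $B(o_k,2r)$, with $|d\zeta_k|\lesssim1/L$.
On $\Omega'\cap B(o_j,2r)$ define
\[
u_j=\sum_k\zeta_k\,g_{jk}A_k .
\]
Only full indices that are not bad occur in this sum, and $u_j=g_{jk}u_k$ on overlaps.
By \eqref{eq:match} and $|K|L^2\lesssim\e_j/L$,
\[
\dist(du_j,\SO(2))\lesssim\frac1L\sum_{k:\,d(o_j,o_k)\le4r,\ k\text{ not bad}}\e_k .
\]
So the maps $u_j$ define a crystal, and $E'(\Omega')\lesssim\sum_j\e_j^2\lesssim F$.
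Finally, $\Omega\setminus\Omega'$ is covered by the bad balls and the empty discs.
By \eqref{eq:dich}, its area is $\lesssim L^2F+L\sum_jn_j\lesssim L^2F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
\textbf{Step 1: $\ell_0\le\ell\le\eta R^{2/3}$.}
By Proposition~\ref{prop:small}(a), every full disc satisfies $\ell^2\lesssim R^4E/\ell^4$.
Combining \eqref{eq:cover} with \eqref{eq:disc},
\begin{equation}\label{eq:first}
N\lesssim\ell P+\frac{R^4}{\ell^4}S+\frac N{\ell^4}.
\end{equation}
The last term is absorbed by the choice of $\ell_0$.

\textbf{Step 2: $\eta^{-1/2}R^{2/3}\le\ell\le R/\sqrt{\ell_0}$.}
Apply Proposition~\ref{prop:coarse} with $L=R^2/\ell^2$, which lies in $[\ell_0,\eta R^{2/3}]$.
We have $L\le\ell\le\eta R$ and $|K|\ell^3\ge1$.
By Corollary~\ref{cor:nE}, every full disc of the coarse crystal satisfies $n+E\gtrsim|K|\ell^3$, that is, $\ell^2\lesssim(R^2/\ell)(n+E)$.
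Since $L^2\le L\ell=R^2/\ell$, \eqref{eq:cover} gives
\[
|\Omega|\le|\Omega'|+|\Omega\setminus\Omega'|\lesssim\frac{R^2}\ell F=\frac{R^2}\ell E(\Omega)+\ell|Z| .
\]
By \eqref{eq:disc}, $N\lesssim\ell P+R^2S/\ell+N/(R^2\ell)$, and the last term is again absorbed.

\textbf{Step 3: The remaining values.}
For $\ell\ge R/\sqrt{\ell_0}$, use $N\lesssim RP$.
Any other $\ell\ge1$ is within a constant factor of a value treated in Step 1.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
By the definition of $w$,
\begin{equation}\label{eq:w}
\max\{R^4/w^4,\ R^2/w\}\le w/\delta^2 .
\end{equation}
Taking $\ell=w$ in \eqref{eq:ineq} and using \eqref{eq:PS} gives $N\lesssim w\,\E(X)$.
In addition, $\E(X)\ge P/2\gtrsim\sqrt N$.
\end{proof}

\subsection{Defect-free configurations}

When there is a global chart, the estimate $E\gtrsim K^2\ell^6$ persists beyond the scale $R^{2/3}$.
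We compare distances along segments in both the reference and the deformed geometry, a device used for multi-well problems in \cite{CS06,JL13}.

\begin{proposition}\label{prop:free}
Let $X$ be defect-free, $\ell_0\le\ell\le\eta R$, and let $D_\ell$ be full. Then $E\gtrsim K^2\ell^6$.
\end{proposition}

\begin{proof}
We may assume $\sqrt E\le|K|\ell^3$.
Let $u:\Omega\to\R^2$ be the map of Proposition~\ref{prop:particles}.
Here $o(1)$ denotes quantities that tend to zero with $\eta$, $\delta_0$ and $1/R_0$.

\textbf{Step 1: Distances do not increase much.}
For all but a proportion $o(1)$ of the pairs $x,y\in D_{\ell/10}$, the segment $[x,y]$ lies on a free chord.
Its geodesic curvature is $O(|K|\ell)$, so its length is $d(x,y)+O(K^2\ell^5)$. Hence
\[
|u(x)-u(y)|\le d(x,y)+CK^2\ell^5+C\int_{[x,y]}\sigma ,
\]
and the last integral has mean $O(\sqrt E)$.

\textbf{Step 2: Distances do not decrease much.}
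For $x\in\Omega\cap D_{\ell/2}$ and $|\xi|<\ell/4$, let $\Phi_t(x,\xi)$, $0\le t\le1$, be the lift through $u$ of the segment $u(x)+t\xi$, starting at $x$.
It stays in $D_\ell$ and exists until it reaches $\partial\Omega$.
For fixed $t$ and $\xi$, the map $x\mapsto\Phi_t(x,\xi)$ is injective and preserves the measure $|\det\nabla u|\,dx=(1+o(1))\,dx$.
A lift that reaches $\partial\Omega$ either starts within distance $10$ of $Z$, or spends a time $\gtrsim1/\ell$ there.
For each $\xi$, the starting points of such lifts thus have measure $O(n\ell)=o(\ell^2)$.

For fixed $x$, the map $\xi\mapsto y=\Phi_1(x,\xi)$ is injective, because $\xi=u(y)-u(x)$, and its Jacobian is $1+o(1)$.
By \eqref{eq:dich}, the pairs $(x,y)$ obtained in this way have measure at least $(1-o(1))|D_{\ell/2}||D_{\ell/4}|$.
They lie in the set $\{x\in D_{\ell/2},\ |y-x|\le(1+o(1))\ell/4\}$.
Consequently they include all but a proportion $o(1)$ of $D_{\ell/10}\times D_{\ell/10}$.
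For these pairs,
\[
d(x,y)\le|u(x)-u(y)|+C\ell\int_0^1\sigma(\Phi_t(x,\xi))\,dt .
\]
By invariance of the measure, the last term has mean $O(\sqrt E)$.

\textbf{Step 3: Four points.}
By Markov's inequality we can choose $x_0\in D(0,\ell/1000)$ and $x_k\in D(\ell e_k/20,\ell/1000)$, $k=1,2,3$, such that all six pairs satisfy
\[
\big||u(x_j)-u(x_k)|-d(x_j,x_k)\big|\lesssim\sqrt E+K^2\ell^5 .
\]
The three angles at $u(x_0)$ are close to $2\pi/3$, so they sum to $2\pi$.
The three geodesic angles at $x_0$ also sum to $2\pi$.
By Legendre's theorem, each angle of a small geodesic triangle differs from that of the plane triangle with the same sides by $\frac13K\cdot\text{area}+O(K^2\ell^4)$.
Comparing the two sums gives
\[
|K|\ell^2\lesssim(\sqrt E+K^2\ell^5)/\ell ,
\]
and the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:free}]
By Proposition~\ref{prop:free}, estimate \eqref{eq:first} now holds for $\ell_0\le\ell\le\eta R$.
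Take $\ell=\max\{\ell_0,w_0\}$.
Since $R^4/w_0^4\le w_0/\delta^2$, we obtain $N\lesssim w_0\,\E(X)$.
As before, $\E(X)\gtrsim\sqrt N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
The upper bound on $P$ follows from \eqref{eq:PS}.
For $\lambda\ge1$, use \eqref{eq:ineq} with $\ell=\lambda w$.
By \eqref{eq:w}, $N\le C\lambda wP+CTN/\lambda$, and $\lambda=2CT$ gives the lower bound.
If $\delta^3R\ge1$, then $w/w_0=(\delta^3R)^{1/5}$.
The last assertion therefore follows from the lower bound in Theorem~\ref{thm:free}.
\end{proof}

\section{Upper bounds}\label{sec:upper}

All our configurations are unions of square patches.
Let $s_0$ be a large absolute constant, and let $Q_0=[-s/2,s/2]^2$ in conformal coordinates centered at some point $o$.

\begin{proposition}\label{prop:patch}
If $s_0\le s\le w$, then $Q_0$ contains a configuration with at least $s^2$ particles and excess energy $O(s)$.
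If $s\le w_0$, it can be chosen defect-free.
\end{proposition}

\subsection{The single crystal}

\begin{proof}[Proof of Proposition~\ref{prop:patch} for $s\le w_0$]
Take $X=\Lambda\cap Q_0$, which has at least $s^2$ points.
Geodesic and Euclidean distances in $Q_0$ agree up to a factor $1+O(s^2/R^2)$.
Since $s^5\le\delta^2R^4$, we have $s^2/R^2\le\delta/\sqrt s$.
For large $s_0$, the energy is thus finite and the bonds are exactly the nearest-neighbor pairs of $\Lambda$.
Hence $X$ is defect-free, $P\lesssim s$, and $\delta^{-2}S\lesssim\delta^{-2}s^6/R^4\le s$.
\end{proof}

\subsection{The hierarchy of grain boundaries}

Here we place low-angle walls \cite{RS50} along a dyadic grid.
The walls become weaker as the grid is refined, much as in branching constructions \cite{KM94}.
The dislocations have hollow cores \cite{Fra51}, whose size equals the smallest dislocation spacing up to a constant.
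Together, these two features remove the logarithm from the energy.

\begin{proof}[Proof of Proposition~\ref{prop:patch} for $w_0<s\le w$]
In this case $s\le\delta R$ and $s^5>\delta^2R^4\ge s^2R^2$, so $s^3>R^2$.
Set $L=R^2/s^2$, and note that $L\ge\delta^{-2}$.

\textbf{Step 1: Cells.}
Consider the closed dyadic subsquares of $Q_0$.
The \emph{cross} of a square is the union of its two midlines.
A square of side $t$ is \emph{split} if it meets the cross of some dyadic square of side $r$ with $tr^2>R^2$.
The square $Q_0$ is split, the parent of a split square is split, and no square of side $t\le L$ is split.
A \emph{cell} is a square that is not split but whose parent is.
The cells tile $Q_0$, and the side $t_q$ of a cell $q$ satisfies $L/2<t_q\le R^{2/3}$.

The sides of touching cells differ by a factor of at most $2$.
Indeed, suppose that $q,q'$ touch and $t_q\ge4t_{q'}$.
The parent of $q'$ meets a cross of some size $r$ with $2t_{q'}r^2>R^2$.
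If $r\le t_q$, then $t_q^3>R^2$, which is impossible.
If $r\ge2t_q$, that cross consists of edges of the grid of side $t_q$, and its distance from $q$ is less than $t_q$.
It then meets $q$, so $q$ is split, again a contradiction.

The number of split squares of side $t$ is $O\big(s^2/(R\sqrt t)\big)$.
If $t^3>R^2$, this follows by counting all squares of side $t$.
Otherwise, the relevant crosses have size $r>R/\sqrt t\ge t$.
There are $(s/r)^2$ of each size, each meets $O(r/t)$ squares, and we sum over dyadic $r$.
Since $s^2/(R\sqrt t)=(s/L)\sqrt{L/t}$, summing over dyadic $t$ gives
\begin{equation}\label{eq:cells}
\sum_{\text{cells }q}\log\frac{4t_q}L\lesssim\frac sL .
\end{equation}

\textbf{Step 2: Reference maps.}
To each dyadic square $Q$, with center $x_Q$ and side $r$, assign the function $F_Q=f_{x_Q}+i\vartheta_Q$.
Here $\vartheta_{Q_0}=0$, and otherwise $\vartheta_Q$ is the imaginary part at $x_Q$ of the function assigned to the parent of $Q$.
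The functions of $Q$ and its parent differ by $O(r^2/R^2)$ on $Q$.
Summing over generations,
\[
|F_q-F_Q|\lesssim r^2/R^2\quad\text{on every dyadic }q\subset Q .
\]
For a cell $q$, let $\psi_q$ be holomorphic with $\psi_q'=e^{F_q}$.
By \eqref{eq:fy} and $t_q^3\le R^2$, we have $|\psi_q'|/\phi=1+O(1/t_q)$ on $q$.

Let $q,q'$ be touching cells, and let $Q$ be the smallest dyadic square containing both.
Their common points lie on the cross of $Q$.
As $q$ is not split, $r^2/R^2\le1/t_q$, and so
\begin{equation}\label{eq:jump}
|\psi_q'-\psi_{q'}'|\lesssim1/t_q\quad\text{on }q\cap q' .
\end{equation}

\textbf{Step 3: A map to the torus.}
We define a map $u$ with values in $\R^2/\Lambda$.
Put $u=0$ at all cell vertices.
On each segment between consecutive vertices, choose an adjacent cell $q$, and let $u-\psi_q$ be a shortest constant-speed path in the torus with the prescribed endpoints.
By \eqref{eq:jump} and the comparability of neighbors, $u-\psi_q$ has tangential derivative $O(1/t_q)$ on the whole boundary of every cell $q$.
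Extend $u-\psi_q$ to $q\setminus\{x_q\}$, constant along rays from $x_q$. Then
\[
|\nabla u-\nabla\psi_q|\lesssim\epsilon(x):=\frac1{|x-x_q|}\quad\text{in }q .
\]
Remove from each cell the concentric square of side $L/100$, and call the remaining set $\Omega_0$.
On $\Omega_0$ we have $\epsilon\lesssim1/L\le\delta^2$.

\textbf{Step 4: The particles.}
Let $X$ be the set of $x$ such that $D(x,10)\subset\Omega_0$ and $u(x)=0$.
Over a unit distance, $\phi$ and $\psi_q'$ vary by $O(s/R^2)$, which is $O(1/t_q)$.
So on any disc $D(x,10)\subset\Omega_0$, the map $u$ lifts to a map into $\R^2$ whose gradient is within $O(\epsilon(x))$ of a constant element of $\phi(x)\SO(2)$.
This lift is bi-Lipschitz for the distance $d$, with constant $1+O(\epsilon(x))$.

Since $\epsilon\lesssim\delta^2$, the configuration has finite energy, and each bond at $x$ has length $1+O(\epsilon(x))$.
Every particle at distance more than $12$ from $\partial\Omega_0$ has six bonds.
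The points of $\Omega_0$ at such a distance have area at least $0.95s^2$.
They are covered by the preimages of the Voronoi hexagons of $\Lambda$ centered at particles, each of area less than $0.9$.
Hence $|X|\ge s^2$.
By \eqref{eq:cells} there are $O(s/L)$ cells, so
\[
P\lesssim s+L\cdot\frac sL\lesssim s,\qquad
S\lesssim\int_{\Omega_0}\epsilon^2\lesssim\sum_q\log\frac{4t_q}L\lesssim\frac sL\le\delta^2s .
\]
By \eqref{eq:PS}, $\E(X)\lesssim s$.
\end{proof}

\subsection{Assembling the patches}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:free}]
We treat Theorem~\ref{thm:main}; for Theorem~\ref{thm:free}, replace $w$ by $w_0$ throughout.
Let $s=\lfloor\min\{w,\sqrt N\}\rfloor\ge1$.
On the sphere, a maximal $2s$-separated set has at least $R^2/s^2$ points, since balls of radius $2s$ have area at most $4\pi s^2$.
On either surface we can therefore choose $k=\lceil N/s^2\rceil$ centers at mutual distance at least $2s$.

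If $s\ge s_0$, place a patch from Proposition~\ref{prop:patch} at each center.
Each lies in a ball of radius $0.8s$, so different patches do not interact.
A patch can be reduced to any smaller number of particles by deleting them in lexicographic order of their coordinates.
This creates only $O(s)$ new boundary particles.
We obtain exactly $N$ particles, with
\[
\E\lesssim ks\le 2N/s\lesssim\sqrt N+N/w .
\]
If $s<s_0$, take $N$ points at mutual distance at least $2$.
Then $\E=3N\lesssim N/s$.
\end{proof}

\appendix
\section{Relating the particle and continuum models}\label{sec:app}

We prove Proposition~\ref{prop:particles}.
Here $o(1)$ denotes quantities that tend to zero with $\delta_0$ and $1/R_0$.

\paragraph{Local geometry.}
Particles are at least $1-\delta$ apart.
Two bonds at a particle therefore make an angle of at least $\pi/3-o(1)$, so there are at most six.
If $x$ has six bonds, the consecutive angles are $\pi/3+o(1)$.
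In that case every particle within distance $1.2$ of $x$ is bonded to $x$; otherwise it would be within $0.7$ of one of the six neighbors.
By the same separation, bonds do not cross, and a triangle of bonds contains no further particle.
The triangles of bonds thus form a simplicial complex.

\paragraph{The isoperimetric bound.}
Let $U=\bigcup_{x\in X}B(x,3/4)$, so that $N\lesssim|U|\le2N$.
The circle of radius $3/4$ about a particle with six bonds is covered by the open balls about its neighbors.
Hence the length of $\partial U$ is $O(P)$.
The isoperimetric inequality on $M$ states that this length squared is at least $4\pi|U|-K|U|^2$.
In the hyperbolic plane this gives $P\gtrsim\sqrt N+N/R$.
On the sphere we have $|U|\le2R^2$, so $P\gtrsim\sqrt N\ge N/R$.

\paragraph{The crystal.}
Call a particle \emph{interior} if it and all its neighbors have six bonds.
Let $Z$ be the set of the other particles, so that $|Z|\le7P$.
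Consecutive neighbors of an interior particle $x$ are bonded.
Its open star $\operatorname{St}(x)$ is therefore a hexagon made of six triangles, and it contains $B(x,0.85)$.
Let $\Omega$ be the union of these stars.
They have bounded overlap, so $N\lesssim|\Omega|+P$.
A point of $\partial\Omega$ lies on a side of one of the hexagons.
At least one endpoint of that side belongs to $Z$, since otherwise the whole side would lie in $\Omega$.
Thus the core radius may be taken to be $2$.

Realize $M$ as a sphere in Euclidean space or a hyperboloid in Minkowski space.
Central projection identifies each geodesic triangle of bonds with the flat triangle on the same vertices.
This identification is consistent along common edges, and it is an isometry up to $O(|K|)$.
Using the resulting barycentric coordinates, let $u_x$ be an orientation-preserving simplicial isomorphism from $\operatorname{St}(x)$ onto the star of $0$ in $\Lambda$.
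Two stars intersect, if at all, in the open star of an edge.
There the two maps differ by an orientation-preserving symmetry of $\Lambda$, which belongs to $G$.
On each triangle,
\[
\sigma\lesssim|K|+\sum_{\text{sides}}|\text{length}-1| .
\]
This proves the remaining bounds in \eqref{eq:disc}.

On $\operatorname{St}(x)$, the gradient of $u_x$ is within $o(1)$ of a single rotation.
Every point $p\in\Omega$ lies within distance $0.6$ of a vertex of its triangle.
If $d(p,Z)>2$, this vertex is interior and its star contains $B(p,1/4)$.
This gives the statement about the oscillation of the angle.

Finally, suppose that $X$ is defect-free.
The map $X\to\Lambda$ sends the six neighbors of an interior particle bijectively onto the six neighbors of its image, and preserves adjacency.
Its simplicial extension $u:\Omega\to\R^2$ therefore agrees on each $\operatorname{St}(x)$ with $u_x$, up to an isometry of the plane. \qed

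\end{document}
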